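\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
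\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Dir}{\mathrm{Dir}}
\newcommand{\les}{\lesssim}

\title{Boundary renormalisation in the full subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study semilinear singular SPDEs with Gaussian noise on a smooth bounded domain, in any dimension and arbitrarily close to criticality. The class includes generalised KPZ systems, the generalised parabolic Anderson model and the dynamical $\Phi^4_{4-\kappa}$ equation. We prove that the Dirichlet problem is renormalised by the counterterms of the whole space. The Neumann problem needs in addition a nonlinear Robin term with finitely many coefficients. These are computed on the tangent half-space, so the curvature of the boundary never enters. For $\Phi^4$ in every effective dimension in $[3,4)$, the Robin term diverges, and omitting it produces the Dirichlet solution.
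\end{abstract}

\tableofcontents

\section{Introduction}

On a torus, the local solution theory of subcritical singular SPDEs is automatic. One checks a power counting condition, and a general theorem supplies finitely many counterterms for which smooth approximations converge. Such theorems exist in regularity structures \cite{Hai14,BHZ19,CH16,BCCH21} and in the flow approach \cite{Duc21,CF24}, and variable coefficients can be handled as well \cite{BSS25}. On domains with boundary, the known results concern particular equations \cite{GH19,Lab19,CvZ21,HP21}. To our knowledge, the only one that reaches the full subcritical regime is the construction of the Dirichlet Anderson Hamiltonian in \cite{MvZ22}. That problem is linear, and its Neumann version in \cite{MvZ22} stops short of three-dimensional white noise.

Gerencs\'er and Hairer \cite{GH22} found the obstruction in the Neumann case. For the parabolic Anderson model and for $\Phi^4_3$ on a three-dimensional cube, the boundary condition needs a logarithmically divergent correction. Both equations lie exactly at the threshold for this effect. A single quadratic object is responsible, and its boundary layer can be computed by reflections. Beyond the threshold the divergences are powers, their number is unbounded as criticality is approached, and each boundary counterterm enters the computation of the later ones. On a curved domain there is no reflection formula either, and it is not clear that finitely many local counterterms suffice.

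In this article we prove that they do, for a general class of equations and for every smooth bounded domain. We also show that the boundary triviality of $\Phi^4_3$ discovered in \cite{GH22} persists up to the critical dimension.

\subsection{General subcritical equations}

Let $D\subset\R^d$, $d\ge1$, be a bounded open set with smooth boundary and outer normal $\nn$. We consider $\R^q$-valued solutions of
\begin{equation}\label{e:SPDE}
(\partial_t-\Delta)u=f_0(x,u,\nabla u)+\sum_{\ft=1}^m f_\ft(x,u)\,\xi_\ft,\qquad u(0)=u_0\in C^\infty(\bar D),
\end{equation}
with either $u=u_0$ or $\partial_\nn u=f_\partial(x,u)$ on $\partial D$. The functions $f_0,\dots,f_m,f_\partial$ are smooth, for $x\in\bar D$. We write $p$ for the gradient variable, $z=(t,x)$, $\|z\|=|t|^{1/2}\vee|x|$, and $\fs=d+2$. Space-time balls $B(z,r)$ refer to $\|\cdot\|$.

\begin{assumption}\label{a:noise}
The noise $\xi$ is a centred stationary Gaussian random distribution on $\R^{1+d}$ with covariance $C$. For some $\theta\in(1,3)$, all entries of $C$ and of $x_i\partial_{x_j}C$ are signed measures whose total variation on any ball of radius $r\le1$ is $\les r^{\fs-2\theta}$.
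\end{assumption}

The regularity of $\xi$ is thus just below $-\theta$. Examples are space-time white noise ($2\theta=d+2$), spatial white noise ($2\theta=d$), and the covariances $\delta(t)|x|^{2-2\theta}$ and $|x|^{-2\theta}$ whenever the power of $|x|$ is locally integrable.

\begin{assumption}\label{a:f}
One of the following holds.
\begin{enumerate}[(A)]
\item $\theta<2$, and $f_0$ is a polynomial in $p$ of some degree $l$ with $l(\theta-1)<\theta$.
\item $\theta\ge2$, the functions $f_1,\dots,f_m$ depend only on $x$, and $f_0,f_\partial$ are odd polynomials in $(u,p)$. Every monomial of $f_0$ of degree $k$ in $u$ and $l$ in $p$ satisfies $k(\theta-2)+l(\theta-1)<\theta$, and every monomial of $f_\partial$ satisfies $k(\theta-2)+1<\theta$.
\end{enumerate}
\end{assumption}

These inequalities are the usual subcriticality conditions. Case (A) contains the generalised KPZ systems $(\partial_t-\Delta)u=\Gamma(u)(\nabla u,\nabla u)+h(u)+g(u)\xi$ for every $\theta<2$. Case (B) contains the $\Phi^4$ equation for every $\theta<3$.

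Let $\rho\in C_c^\infty(\R^{1+d})$ have integral $1$, let $\rho_\eps(t,x)=\eps^{-\fs}\rho(t/\eps^2,x/\eps)$, and put $\xi_\eps=\rho_\eps*\xi$. In \eqref{e:counterterms} below we define counterterms of the form
\[
\fC_\eps(x,u,p)=\sum_j c_{j,\eps}\,\Theta_j(x,u,p),\qquad
\fB_\eps(x,\nn,u)=\sum_j b_{j,\eps}(\nn)\,\Theta^\partial_j(x,u).
\]
The sums are finite, and $\Theta_j,\Theta_j^\partial$ are explicit expressions in the derivatives of the nonlinearities. The constants $c_{j,\eps}$ are computed on the whole space. The number $b_{j,\eps}(\nn)$ is computed on a half-space with outer normal $\nn$, and it is continuous in $\nn$. None of these coefficients depends on $D$ or on $u_0$. The regularised equation is
\begin{equation}\label{e:eSPDE}
(\partial_t-\Delta)u=f_0(x,u,\nabla u)+\sum_{\ft=1}^m f_\ft(x,u)\,\xi_{\ft,\eps}-\fC_\eps(x,u,\nabla u),\qquad u(0)=u_0.
\end{equation}
By a solution we mean a continuous mild solution whose gradient lies in every $L^r$, $r<\infty$. It is unique by the usual short-time contraction argument.

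For $\alpha>0$, let $\cC^\alpha_T$ be the parabolic H\"older space on $[0,T]\times\bar D$. For $\alpha<0$, let it be the parabolic H\"older--Besov space on $(-\infty,T)\times\R^d$, functions being extended by zero. We say that $u_\eps$ \emph{converges locally} if for every $\alpha<2-\theta$, $\alpha\neq0$, there is a random time $T>0$ such that $u_\eps$ exists on $[0,T]$ with probability tending to $1$, and converges in probability in $\cC^\alpha_T$. Assumptions \ref{a:noise} and \ref{a:f} are in force throughout.

\begin{theorem}\label{t:D}
The solution $u_\eps^\Dir$ of \eqref{e:eSPDE} with $u_\eps^\Dir=u_0$ on $\R_+\times\partial D$ converges locally as $\eps\to0$. Its limit $u^\Dir$ does not depend on $\rho$.
\end{theorem}

Our main result is the corresponding statement for the Neumann problem.

\begin{theorem}\label{t:N}
The solution $u_\eps$ of \eqref{e:eSPDE} with
\begin{equation}\label{e:bc}
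\partial_\nn u_\eps=f_\partial(x,u_\eps)-\fB_\eps(x,\nn(x),u_\eps)\qquad\text{on }\R_+\times\partial D
\end{equation}
converges locally as $\eps\to0$, and its limit does not depend on $\rho$. If $\xi$ is replaced by $\sigma\xi$ and $\sigma\to0$, this limit converges locally to the solution of \eqref{e:SPDE} with $\xi=0$ and $\partial_\nn u=f_\partial(x,u)$.
\end{theorem}

The last assertion shows that the limit retains the prescribed boundary condition. By Theorem \ref{t:triv} below, convergence alone would not guarantee this.

\begin{remark}
The counterterms are indexed by trees $\tau$ of degree $|\tau|>-2$. Such a tree contributes at order $\eps^{|\tau|}$ in the bulk and at order $\eps^{|\tau|+1}$ on the boundary, see Corollary~\ref{c:size}. Curvature and the initial time enter one order later, which is why they need no counterterm. For example, take $(\partial_t-\Delta)u=g(u)\xi$ with spatial white noise in $d=3$. Then $\fB_\eps=b_\eps(\nn)\,g'(u)g(u)$, a nonlinear version of the Robin term in \cite{GH22}.
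\end{remark}

\begin{remark}
The results are local in time and concern smooth initial data and smooth domains. In particular they do not cover the cube of \cite{GH22}. Oddness in (B) is used only in Lemma~\ref{l:trees}(iv), to exclude divergences of degree at most $-2$, which would be independent of the solution.
\end{remark}

\subsection{The dynamical \texorpdfstring{$\Phi^4_{4-\kappa}$}{Phi4} equation}\label{s:phi4}

Let $q=m=1$, $f_0=-u^3$, $f_1=1$ and $f_\partial=0$. Let either $d=3$ and $\xi$ be space-time white noise, so that $\theta=5/2$, or $d=4$ and $C=\delta(t)|x|^{2-2\theta}$ with $\theta\in[5/2,3)$. The latter noise scales like white noise in dimension $2\theta-2\in[3,4)$. Take $\rho$ nonnegative and radial in $x$, and let $u_0$ vanish on $\partial D$. Then \eqref{e:eSPDE} and \eqref{e:bc} take the form
\[
(\partial_t-\Delta)u=-u^3+A_\eps u+\xi_\eps,\qquad \partial_\nn u=B_\eps u,
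\]
with two real constants.

\begin{theorem}\label{t:triv}
One has $B_\eps\to+\infty$, and $B_\eps\asymp\eps^{5-2\theta}$ if $\theta>5/2$. Let $(\lambda_\eps)$ be any family of real numbers that is bounded below, for instance $\lambda_\eps=0$. Then the solution of \eqref{e:eSPDE} with
\[
\partial_\nn u_\eps+\lambda_\eps u_\eps=0\qquad\text{on }\R_+\times\partial D
\]
converges locally to $u^\Dir$.
\end{theorem}

The range of $\theta$ is sharp. For $2\le\theta<5/2$ one has $B_\eps=0$, and Theorem \ref{t:N} applies to the uncorrected Neumann problem.

\subsection{The localisation step}

We work one scale at a time. At scale $\nu$, a tree $\tau$ has an expectation $X_\nu$ of size $\nu^{|\tau|}$. We subtract from it a bulk term and a surface term, both computed in flat space. We then show that the difference, observed at a larger scale $\mu$, gains almost two powers of $\nu/\mu$. To do so we must know that $X_\nu$ is close to its analogue on the tangent half-space. This comparison is as singular as the original problem, so it becomes part of the induction hypothesis. The main point, Proposition \ref{p:loc}, is that the subtraction improves the comparison by the same factor as it improves the bound. Every boundary layer is estimated in this way, and none has to be computed.

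The surrounding framework is the renormalisation group approach of Kupiainen \cite{Kup16} and Duch \cite{Duc21}. The induction on cumulants is Duch's. The truncated flow with a remainder comes from \cite{DGR23}, the use of elementary differentials from \cite{CF24}, and a formulation with trees appears in \cite{BM25}. From \cite{GH19} we take the splitting of the heat kernel into a free part and a boundary part. From \cite{GH22} we take the replacement of a boundary layer by a surface measure, and the idea of deducing triviality from estimates that are uniform in a Robin parameter. Surface counterterms in perturbative field theory go back to \cite{DD81,Sym81}, and were treated by flow equations on a half-space in \cite{BK22}. In \cite{FMM26}, a comparison of flows gives constant counterterms for the harmonic oscillator with a random potential.

Section \ref{s:prelim} contains the power counting, the norms and the kernel bounds. Section~\ref{s:corr} defines the counterterms and proves the localisation estimate. Section \ref{s:models} constructs the stochastic objects, and Section \ref{s:proofs} solves the equation. The heat kernel estimates are proved in the appendix.

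\section{Preliminaries}\label{s:prelim}

\subsection{Trees}

Both assumptions survive a small increase of $\theta$, so we take $\theta$ irrational. The \emph{types} $\ft\in\{0,\partial,1,\dots,m\}$ have degrees $|0|=0$, $|\partial|=-1$, and $|\ft|=-\theta$ for the noise types $1,\dots,m$. In case (A) we regard $g(x,u)p^l$ as a monomial with $k=0$. Put $\alpha=2-\theta-\delta$ and $\alpha_-=\alpha\wedge0$. We choose $\delta\in(0,1)$ so small that $\alpha>0$ in case (A), $\alpha>-1$ in case (B), and every monomial of every $f_\ft$ satisfies
\begin{equation}\label{e:subcrit}
|\ft|+k\alpha_-+l(\alpha-1)\ge\alpha-2+\delta .
\end{equation}
This inequality also holds for $k=l=0$. Fix an integer $N$ with $\alpha-2+N\delta/2\ge1$.

A \emph{tree} $\tau$ is a rooted tree on $\{1,\dots,n_\tau\}$, $n_\tau\le N$, whose root we denote by $o$. Each vertex $v$ carries a type $\ft_v$ and a component $i_v\in\{1,\dots,q\}$. Each edge $e=(v,w)$, where $w$ is a child of $v$, carries an index $j_e\in\{0,\dots,d\}$. Writing $p_0=u$, set
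\[
\Upsilon_v(x,u,p)=\Big(\prod_{e=(v,w)}\frac{\partial}{\partial p_{j_e}^{i_w}}\Big)f^{i_v}_{\ft_v}(x,u,p).
\]
We require $\Upsilon_v\not\equiv0$ unless $v$ is a leaf. A connected part of a tree is again a tree, up to a relabelling that affects none of our constructions. Let $|e|=2$ if $j_e=0$ and $|e|=1$ otherwise, and define
\[
|\tau|=\sum_v|\ft_v|+\sum_e|e|.
\]
Which trees have $|\tau|\le0$ or $|\tau|\le-1$ is not affected by a sufficiently small increase of $\theta$. Let $\omega_v\le0$ be the minimum of $k\alpha_-+l(\alpha-1)$ over the monomials of $\Upsilon_v$, with $\omega_v=0$ if there are none. A tree is \emph{even} or \emph{odd} according to its number of noise vertices.

\begin{lemma}\label{l:trees}
Every tree has the following properties.
\begin{enumerate}[(i)]
\item $|\tau|+\sum_v\omega_v\ge\alpha-2+n_\tau\delta$. In particular $|\tau|\ge-\theta+(n_\tau-1)\delta$.
\item If $|\tau|\le-1$, then no $\Upsilon_v$ depends on the gradient variable.
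\item If $n_\tau\ge2$ and $\tau$ has a leaf of type $\ft$, then $|\tau|>|\ft|$.
\item If $\tau$ is even, then $|\tau|>-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:subcrit} and $\alpha\ge\alpha_-$, every vertex satisfies
\begin{equation}\label{e:vertex}
|\ft_v|+\omega_v+\sum_{e=(v,w)}(|e|+\alpha-2)\ge\alpha-2+\delta .
\end{equation}
Summing over all vertices gives (i). Summing over all vertices but the given leaf gives (iii). If $\Upsilon_v$ depends on the gradient, then $\omega_v\le\alpha-1$, so (ii) follows from (i). In case (A), so does (iv).

In case (B), suppose that $|\tau|\le-2$. By (i), no $\Upsilon_v$ depends on $(u,p)$. By (iii) and the additivity of the noise, the noise vertices are exactly the leaves. A derivative of even order of an odd function cannot be a nonzero constant. Hence every other vertex has an odd number of children, and the number of leaves is odd.
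\end{proof}

We fix $\gamma\in(0,1)$ such that $|\tau|+1+\gamma>0$ for all even trees.

\subsection{Distributions at a given scale}

A \emph{geometry} is either $Q=\R\times\cO$, where $\cO$ is $\R^d$, an open half-space or $D$, or else $Q=Q_1:=(0,1)\times D$, in which case $\cO=D$. Its lateral boundary is denoted by $\Sigma$, with surface measure $\delta_\Sigma$. We write $|x|_\partial$ for the distance to $\partial\cO$, and $\pi$ for the nearest point projection onto it. Spatial maps act on space-time by fixing $t$.

Scales $\mu,\nu$ belong to $\{1,\frac12,\frac14,\dots\}$. On $D$ we only use scales below a small $\mu_0$. For a function of one or several points of $\R\times\bar\cO$, let
\[
|\psi|_{\mu,r}=\max_k\ \mu^{|k|}\sup|\partial^k\psi| ,
\]
where $\partial^k$ contains at most $r$ derivatives and $|k|$ is its parabolic order. Test functions are smooth up to the boundary and satisfy \emph{no} boundary condition. By Stein's extension theorem \cite[Ch.~VI]{Ste70} they extend across the boundary with comparable norms, uniformly in $\mu$. Taylor's formula may therefore be used as in $\R^{1+d}$.

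A \emph{chart} is a map $\Phi$ from a half-space $H$ to a domain $\cO$, considered on a region $\cU\subset\bar H$. It has a radius $R$ and a defect $h\le h_0$, and it is of one of two kinds.
\begin{itemize}
\item \emph{Curved charts.} Here $\cO=D$, and $H$ is the tangent half-space at some $y\in\partial D$. If $g$ parametrises $\partial D$ near $y$ as a graph over $\partial H$, then $\Phi(x)=g(\pi x)-|x|_\partial\,\nn(g(\pi x))$. We take $\cU=\bar H\cap B(y,R)$ and $h=R$.
\item \emph{Flat charts.} Here $\Phi$ is a rotation, $\cO=\Phi H$, $\cU=\bar H$, $R=1$ and $h=|D\Phi-I|$.
\end{itemize}
In both cases $\Phi$ preserves $|\cdot|_\partial$ and commutes with $\pi$. On $\cU$, and for $\mu\le R$, it satisfies
\begin{equation}\label{e:chart}
|D\Phi-I|_{\mu,r}\les h,\qquad |\nn\circ\Phi-\nn_H|\les h\quad\text{on }\partial H .
\end{equation}
We put $(\Phi^*X)(\psi)=X(\psi\circ\Phi^{-1})$, with $\Phi$ acting on every variable. An estimate in a curved chart of radius $R$ may use earlier estimates with a fixed multiple of $R$. This happens finitely often, and we choose $h_0$ and then $\mu_0$ accordingly.

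The correlations of the noise are recorded by a weight. Let $M\ge0$ be an even function, to be specified in Section \ref{s:models}, with
\begin{equation}\label{e:M}
\int_{B(z,r)}M\les r^{\fs-2\theta},\qquad z\in\R^{1+d},\ r\le1 .
\end{equation}
Given a constant $L$, set
\[
\sm_\mu(z,z')=\mu^{2\theta-\fs}\int_{B(z-z',L\mu)}M,\qquad
\sw_\mu(z_1,\dots,z_n)=\sum_{\mathbb T}\prod_{\{i,j\}\in\mathbb T}\sm_\mu(z_i,z_j).
\]
The sum runs over the spanning trees of $\{1,\dots,n\}$, so $\sw_\mu=1$ for $n=1$. In a chart we replace $\sm_\mu(z,z')$ by the integral of $\sm_\mu(\Phi_sz,\Phi_sz')$ against $\delta_0+\delta_1+ds$ on $[0,1]$. Here the maps $\Phi_s=(1-s)\,\mathrm{id}+s\Phi$ are uniformly bi-Lipschitz. In either case $\sm_\mu$ is symmetric and bounded, and moving its arguments by $O(\mu)$ amounts to increasing $L$.

A \emph{forest} $\cF=(\tau_1,\dots,\tau_n)$ is a list of trees with at most $2N$ vertices in total. Its degree is $|\cF|=\sum|\tau_i|$. A distribution indexed by $\cF$ has one variable $z_v\in\R\times\bar\cO$ for each vertex. It has \emph{range} $\mu$ if $\|z_v-z_w\|\le\mu$ on its support for all edges $(v,w)$.

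\begin{definition}\label{d:O}
For such a distribution, $X=O_\mu(A)$ means that for some $r$ and $L$
\begin{equation}\label{e:O}
|X(\psi)|\le L\,A\,\mu^{n\fs}\,\sw_\mu(z_1,\dots,z_n)\,|\psi|_{\mu,r}
\end{equation}
whenever the root of each $\tau_i$ lies in $B(z_i,\mu)$ on the support of $\psi$. In a chart we require this only for $z_i\in\R\times\cU$ and $\mu\le R$. For a family $X=(X^Q)$ indexed by the geometries, we write $X\prec_\mu A$ if
\[
X^Q=O_\mu(A)\ \text{ for every }Q,\qquad
\Phi^*X^{\R\times\cO}-X^{\R\times H}=O_\mu(h^\gamma A)\ \text{ in every chart}.
\]
For $\mu>\mu_0$ this refers to the flat geometries and flat charts only.
\end{definition}

The numbers $r$ and $L$ are always uniform in the scales, geometries and charts, in $\eps$, and in the Robin parameter introduced below. They may grow at each step of a finite induction.

\begin{lemma}\label{l:coarse}
Let $X$ have range $\nu\le\mu$. If $X\prec_\nu A$, then $X\prec_\mu A\,(\nu/\mu)^{2\theta(n-1)}$.
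\end{lemma}

\begin{proof}
Split $\psi$ by a partition of unity at scale $\nu$ in each root variable, indexed by a parabolic lattice. For $w\in B(z,2\mu)$, bounded overlap gives
\[
\sum_{w'\in B(z',2\mu)}\sm_\nu(w,w')\les(\nu/\mu)^{2\theta-\fs}\,\sm_\mu(z,z'),
\]
where $w'$ runs over the lattice and $L$ is larger on the right. For each spanning tree, apply this $n-1$ times, starting from the leaves. The remaining sum has $O((\mu/\nu)^\fs)$ terms.
\end{proof}

For $n=1$, the same partition of unity gives a counting bound. If $X=O_\nu(A)$, and the root is confined to $J$ balls of radius $\nu$ on the support of $\psi$, then
\begin{equation}\label{e:count}
|X(\psi)|\les J\,A\,\nu^\fs\,|\psi|_{\nu,r}.
\end{equation}
When $X$ has range $O(\nu)$, the norm only needs to be taken within $O(\nu)$ of the diagonal.

\subsection{Kernel bounds}

For $a\in[0,\infty]$, let $G(z,z')$ be the heat kernel of $\cO$ with boundary condition $\partial_\nn+a=0$, where $a=\infty$ means Dirichlet. Let $P$ be the free heat kernel and $Z(z,z')=G(z,z')-P(z-z')$. Fix a smooth even $\chi:\R\to[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Define
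\[
K_\mu(z,z')=\chi\Big(\frac{t-t'}{\mu^2}\Big)\chi\Big(\frac{|x-x'|}{\mu}\Big)\Big(P(z-z')+\chi\Big(\frac{|x|_\partial}{\mu}\Big)Z(z,z')\Big),
\qquad \dot K_\mu=K_\mu-K_{\mu/2}.
\]
Below, $\partial_0$ is the identity and $\partial_1,\dots,\partial_d$ are the spatial derivatives in the first variable.

\begin{lemma}\label{l:kernels}
The following hold for all $r$, uniformly in $a\in[0,\infty]$.
\begin{enumerate}[(i)]
\item $|K_\mu|+\|z-z'\|\,|\nabla_xK_\mu|\les\|z-z'\|^{2-\fs}\,\one_{\|z-z'\|\le\mu}$. For $|x|_\partial\ge\mu$, the kernel $K_\mu$ equals that of $\R^d$.
\item $|\dot K_\mu|_{\mu,r}\les\mu^{2-\fs}$. The kernel $G-K_\mu$ is smooth and vanishes for $t\le t'$. Both kernels are continuous functions of $a$ with values in $C^\infty_{\mathrm{loc}}((\R\times\bar\cO)^2)$.
\item In every chart, for $\mu\le R$ and $x,x'\in\cU$, one has $|\dot K^\cO_\mu\circ\Phi-\dot K^H_\mu|_{\mu,r}\les h^\gamma\mu^{2-\fs}$.
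\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{s:app}. For smooth noise we also need an elementary bound.

\begin{lemma}\label{l:crude}
Consider an integral indexed by a rooted tree, with one variable per node. The variable ranges over $Q$ for a bulk node and over $\Sigma$ for a boundary node. Suppose each edge $e$ carries the kernel $\|z-z'\|^{\beta_e-\fs}\one_{\|z-z'\|\le\mu}$ with $\beta_e\in\{1,2\}$, and that $\beta_e=2$ whenever the parent is a boundary node. If there are $n_\partial$ boundary nodes and the root is confined to a ball of radius $\mu$, then the integral is $\les\mu^{\fs+\sum\beta_e-n_\partial}$.
\end{lemma}

\begin{proof}
Let $\ell(z)=1+\log_+(\mu/|x|_\partial)$ and integrate from the leaves. By H\"older's inequality, the integral of a kernel over $Q$ against any power of $\ell$ is $\les\mu^{\beta_e}$. Its integral over $\Sigma$ is $\les\mu$ if $\beta_e=2$, and $\les\ell(z)$ if $\beta_e=1$. By assumption, the factors $\ell$ only arise at bulk nodes.
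\end{proof}

\section{Boundary corrections}\label{s:corr}

\subsection{The counterterms}

Let $X=(X^Q)$ be indexed by a tree $\tau$, with $X^Q$ supported where all variables lie in $\bar Q$. We call $X$ \emph{local at scale $\nu$} if it has range $\nu$, its members on the whole space and on half-spaces are covariant under translations, and
\[
X^{\R\times\cO}=X^{\R^{1+d}}\ \text{ on }\{|x_o|_\partial>N\nu\},\qquad
X^{Q_1}=X^{\R\times D}\ \text{ on }\{N\nu^2<t_o<1-N\nu^2\}.
\]
A function $\eta$ of a single point is understood as the test function $\eta(z_o)$. Put $\vartheta_\nu(z)=\chi(|x|_\partial/4N\nu)$. By translation invariance, there are $c\in\R$, $c_v\in\R^d$ and $b(\nn)\in\R$ with
\begin{equation}\label{e:constants}
\begin{gathered}
X^{\R^{1+d}}(\eta)=c\int\eta,\qquad X^{\R^{1+d}}\big(\eta\,(x_v-x_o)\big)=c_v\int\eta,\\
X^{\R\times H}(\vartheta_\nu\,\eta\circ\pi)-c\int_{\R\times H}\vartheta_\nu\,\eta\circ\pi=b(\nn_H)\int_\Sigma\eta .
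\end{gathered}
\end{equation}
By locality, $b$ does not change if the cutoff is widened. So the constants are linear in $X$, also when families of different scales are added. We reset $c$ to $0$ if $|\tau|>0$, and we reset $c_v$ and $b$ to $0$ if $|\tau|>-1$. The \emph{local part} of $X$ is then
\[
(\Lambda X)^Q(\psi)=\int_Q\Big(c\,\psi+\sum_{v\ne o}c_v\cdot\nabla_{x_v}\psi\Big)(z,\dots,z)\,dz+\int_\Sigma b(\nn(x))\,\psi(z,\dots,z)\,dz .
\]
It is defined in every geometry, but uses only the flat members of $X$.

Fix $\eps>0$ and $a\in[0,\infty]$. For a single vertex of type $0$, $\partial$ or $\ft\ge1$, let $W_0^\tau$ be $\one_Q$, $\delta_\Sigma$ or $\one_Q\xi_{\ft,\eps}$, respectively. If $A$ is a set of edges of $\tau$, let $\tau\setminus A$ be the forest obtained by deleting them, and put $K^A_\mu=\prod_{e=(v,w)\in A}\partial_{j_e}K_\mu(z_v,z_w)$. By induction on $n_\tau$, define
\begin{equation}\label{e:W}
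W^\tau_\mu=\sum_{A}K_\mu^A\bigotimes_{\sigma\in\tau\setminus A}W_0^\sigma,\qquad
U^\tau_\mu=\E\sum_{A\ne\emptyset}K_\mu^A\bigotimes_{\sigma\in\tau\setminus A}W_0^\sigma,
\end{equation}
and $W^\tau_0=-\Lambda U_1^\tau$ for $n_\tau\ge2$. The derivatives in $W_0^\sigma$ act by Leibniz' rule, so each term of \eqref{e:W} is a sum of integrals with one node for each $\sigma$.

These integrals converge absolutely. Indeed, if $W_0^\sigma$ contains a derivative or a surface measure, then $|\sigma|\le-1$. By Lemma \ref{l:trees}(ii), every edge of $A$ with parent in $\sigma$ then has $j_e=0$. Moreover, no derivative acts on the root of $\sigma$. Thus Lemma \ref{l:crude} applies.

By Lemma \ref{l:kernels}(i), $U^\tau_\mu$ is local at scale $\mu$. By dominated convergence, as $\mu\to0$ we have $W^\tau_\mu(\psi)\to W_0^\tau(\psi)$ with all moments, and the constants of $U^\tau_\mu$ tend to $0$. Write $c^\tau,c_v^\tau,b^\tau$ for the constants of $U_1^\tau$. The first two do not depend on $a$. The third is continuous in $(\nn,a)$, by dominated convergence after rotating $H$ to a fixed half-space. Finally, expanding $K_\mu=K_{\mu/2}+\dot K_\mu$ gives
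\begin{equation}\label{e:flow}
W^\tau_\mu=\sum_A\dot K_\mu^A\bigotimes_{\sigma\in\tau\setminus A}W^\sigma_{\mu/2}.
\end{equation}

Only even trees all of whose leaves are noises have nonzero constants. For odd trees, $U^\tau_\mu=0$ by the symmetry $\xi\to-\xi$. A leaf of type $0$ forces $|\tau|>0$. A leaf of type $\partial$ forces $|\tau|>-1$, and makes $U^\tau_\mu$ vanish on the whole space.

With $(e_i)$ the basis of $\R^q$, the counterterms are
\begin{equation}\label{e:counterterms}
\begin{aligned}
\fC_\eps&=\sum_{n_\tau\ge2}\frac{e_{i_o}}{n_\tau!}\Big(c^\tau\prod_v\Upsilon_v+\sum_{w\ne o}\big(c^\tau_w\cdot(\nabla_x+p\,\partial_u)\Upsilon_w\big)\prod_{v\ne w}\Upsilon_v\Big),\\
\fB^a_\eps&=\sum_{n_\tau\ge2}\frac{e_{i_o}}{n_\tau!}\,b^\tau(\nn)\prod_v\Upsilon_v,\qquad \fB_\eps=\fB^0_\eps .
\end{aligned}
\end{equation}
By Lemma \ref{l:trees}(ii), $\fB^a_\eps$ does not depend on the gradient.

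\subsection{The localisation estimate}

\begin{proposition}\label{p:loc}
Let $X$ be indexed by $\tau$ and local at scale $\nu$, with $X\prec_\nu\nu^{|\tau|}$.
\begin{enumerate}[(i)]
\item One has $|c|\les\nu^{|\tau|}$ and $|c_v|+\|b\|_{C^\gamma(S^{d-1})}\les\nu^{|\tau|+1}$. For $\mu\le\nu$,
\[
\Lambda X\prec_\mu\nu^{|\tau|}\ \text{ if }|\tau|>-1,\qquad \Lambda X\prec_\mu\nu^{|\tau|+1}\mu^{-1}\ \text{ if }|\tau|\le-1 .
\]
\item For $\mu\ge\nu$, one has $X-\Lambda X\prec_\mu\nu^{|\tau|}(\nu/\mu)^\beta$. Here $\beta=0$ if $|\tau|>0$, $\beta=1$ if $-1<|\tau|\le0$, and $\beta=1+\gamma$ if $|\tau|\le-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) In \eqref{e:constants}, take for $\eta$ a bump at scale $\nu$. Then $\int\eta\asymp\nu^\fs$ and $\int_\Sigma\eta\asymp\nu^{\fs-1}$, which gives the bounds on $|c|$, $|c_v|$ and $|b|$. In a flat chart,
\[
\big(b(\nn_{\cO})-b(\nn_H)\big)\int_\Sigma\eta=(\Phi^*X^{\R\times\cO}-X^{\R\times H})(\vartheta_\nu\,\eta\circ\pi),
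\]
which gives the H\"older bound. The claims about $\Lambda X$ follow. Indeed, by \eqref{e:chart}, a chart changes the volume element, the surface element and the gradient by a relative error $O(h)$, and it changes $b(\nn)$ by $O(h^\gamma\nu^{|\tau|+1})$.

(ii) Let $Y=X-\Lambda X$. By (i), $Y\prec_\nu\nu^{|\tau|}$, so Lemma \ref{l:coarse} settles the case $|\tau|>0$. We next treat $|\tau|\le-1$, writing $Y^\cO$ for $Y^{\R\times\cO}$. Locality and \eqref{e:constants} give two cancellations:
\begin{align}
Y^\cO(\eta)=0\quad\text{and}\quad Y^\cO\big(\eta\,(x_v-x_o)\big)&=0&&\text{if }\operatorname{supp}\eta\subset\{|x|_\partial>N\nu\},\label{e:c1}\\
Y^H(\vartheta_\nu\,\eta\circ\pi)&=0&&\text{for every half-space }H.\label{e:c2}
\end{align}
Let $\psi$ be a test function with root in a ball of radius $\mu$ and $|\psi|_{\mu,r+2}\le1$. Let $\bar\psi$ be its restriction to the diagonal, and set
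\[
\sT\psi=\bar\psi(z_o)+\sum_{v\ne o}(\nabla_{x_v}\psi)(z_o,\dots,z_o)\cdot(x_v-x_o).
\]
We write $\psi=\psi_1+\psi_2+\psi_3+\psi_4$, where
\[
\psi_1=\psi-\sT\psi,\quad \psi_2=(1-\vartheta_\nu)\sT\psi,\quad \psi_3=\vartheta_\nu(\sT\psi-\bar\psi\circ\pi),\quad\psi_4=\vartheta_\nu\,\bar\psi\circ\pi .
\]
On the whole space, $\vartheta_\nu=0$. Put $I=\mu^\fs\nu^{|\tau|}$.

\emph{Step 1: the geometries $\R\times\cO$.} Within $O(\nu)$ of the diagonal, Taylor's formula gives $|\psi_1|_{\nu,r}\les(\nu/\mu)^2$ and $|\psi_3|_{\nu,r}\les\nu/\mu$. The root is confined to $O((\mu/\nu)^\fs)$ balls of radius $\nu$ for $\psi_1$, and to $O((\mu/\nu)^{\fs-1})$ such balls for $\psi_3$. By \eqref{e:count},
\begin{equation}\label{e:13}
|Y^\cO(\psi_1+\psi_3)|\les I\,(\nu/\mu)^2 .
\end{equation}
By \eqref{e:c1}, $Y^\cO(\psi_2)=0$. On a half-space, $Y^H(\psi_4)=0$ by \eqref{e:c2}.

On $D$, split $\bar\psi|_\Sigma$ into $O((\mu/\nu)^{\fs-1})$ pieces $\eta_i$ by a partition of unity at scale $\nu$. For each piece, use a curved chart centred on its support, with $R$ a fixed multiple of $\nu$. This chart preserves $\vartheta_\nu$ and commutes with $\pi$. So \eqref{e:c2} gives
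\[
|Y^D(\vartheta_\nu\,\eta_i\circ\pi)|=\big|(\Phi^*Y^D-Y^H)(\vartheta_\nu\,\eta_i\circ\Phi\circ\pi)\big|\les\nu^{\gamma+\fs+|\tau|}.
\]
Summing over $i$, we obtain
\begin{equation}\label{e:4}
|Y^D(\psi_4)|\les\mu^\gamma\,I\,(\nu/\mu)^{1+\gamma}.
\end{equation}
This proves the bound on $Y^\cO$, with a spare factor $\mu^\gamma$ in \eqref{e:4}.

\emph{Step 2: the geometry $Q_1$.} Let $\zeta(t_o)$ be a cutoff with $|\zeta|_{\nu,r}\les1$, supported in $(N\nu^2,1-N\nu^2)$ and equal to $1$ on $[2N\nu^2,1-2N\nu^2]$. Then $Y^{Q_1}(\zeta\psi)=\sum_jY^D(\zeta\psi_j)$. Step 1 applies to these four terms, because the factor $\zeta$ changes neither their size at scale $\nu$ nor the forms required in \eqref{e:c1} and \eqref{e:c2}. In $Y^{Q_1}((1-\zeta)\psi)$, the root is confined to $O((\mu/\nu)^{\fs-2})$ balls. This term is therefore $\les I(\nu/\mu)^2$.

\emph{Step 3: the comparison.} Take a chart with $R\ge\mu$, and decompose a test function $\psi$ on $H$ as above. The proof of \eqref{e:13} used no cancellation. It therefore applies to $\Phi^*Y^\cO-Y^H$, with the extra factor $h^\gamma$. Since $Y^H(\psi_2+\psi_4)=0$, it remains to bound $Y^\cO((\psi_2+\psi_4)\circ\Phi^{-1})$. In a flat chart this vanishes by \eqref{e:c1} and \eqref{e:c2}.

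In a curved chart we have $\mu\le h$. The function $\psi_4\circ\Phi^{-1}$ is of the form treated in \eqref{e:4}, and the spare factor is at most $h^\gamma$. In $\psi_2\circ\Phi^{-1}$, replace $\Phi^{-1}x_v-\Phi^{-1}x_o$ by $D\Phi^{-1}(x_o)(x_v-x_o)$. The resulting function is annihilated by $Y^D$, by \eqref{e:c1}. The error has norm $|\cdot|_{\nu,r}\les\nu^2/\mu\le h(\nu/\mu)^2$, so it contributes $\les hI(\nu/\mu)^2$. This completes the case $|\tau|\le-1$.

For $-1<|\tau|\le0$, take instead $\sT\psi=\bar\psi(z_o)$, $\psi_3=\vartheta_\nu\sT\psi$ and $\psi_4=0$. Then \eqref{e:13} and its analogue in charts hold with $\nu/\mu$ in place of $(\nu/\mu)^2$. The first identity in \eqref{e:c1} removes both $\psi_2$ and $\psi_2\circ\Phi^{-1}$. Step 2 is unchanged.
\end{proof}

\subsection{\texorpdfstring{$\Phi^4$}{Phi4}: the leading boundary constant}

For Theorem \ref{t:triv} we need the sign of one constant. We use the setting of Section \ref{s:phi4}, with the exact value of $\theta$. Let $\tau_*$ consist of a root of type $0$ with two noise children.

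\begin{lemma}\label{l:sign}
As $\eps\to0$, one has $b^{\tau_*}\to+\infty$, uniformly for $a$ in bounded sets. If $\theta>5/2$, then $b^{\tau_*}\asymp\eps^{5-2\theta}$, with the same uniformity.
\end{lemma}

\begin{proof}
Let $H=\{x_d>0\}$ and $\Psi=K_1(\one_Q\xi_\eps)$. Then $b^{\tau_*}=\int_0^\infty(\E\Psi^2(s)-c^{\tau_*})\,ds$, where $s=x_d$. Let $\bar z$ denote the reflection of $z$ in $\partial H$, and let $\hat P=e^{-t}P$. Define $\hat\Psi$, $\hat c$ and $\hat b$ in the same way from the kernels $\hat K(z,z')=\hat P(z-z')+\hat P(z-\bar z')$ on $H$ and $\hat P$ on $\R^d$.

We first show that $b^{\tau_*}=\hat b+O(1)$. The Robin kernel of $H$ is
\[
G(z,z')=P(z-z')+P(z-\bar z')-2a\int_0^\infty e^{-ar}P(z-\bar z'+re_d)\,dr,
\]
where $e_d$ is the inward normal. The last term is $\les a(\|z-z'\|+s)^{1-d}$. Fix $\kappa\in(2\theta-5,1)$. For $s\le N$ it follows that $|K_1-\hat K|\les s^{-\kappa}\|z-z'\|^{1+\kappa-d}$, with exponential decay at large distances. The covariance $C_\eps$ of $\xi_\eps$ satisfies \eqref{e:M}. Decomposing $K_1-\hat K$ and $K_1+\hat K$ into dyadic shells therefore gives
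\[
|\E\Psi^2(s)-\E\hat\Psi^2(s)|\les s^{-\kappa}\sum_{\mu,\nu\le1}\nu^{3+\kappa}\mu^2(\mu\vee\nu)^{-2\theta}\les s^{-\kappa}.
\]
In the same way, $|c^{\tau_*}-\hat c|\les1$, and $\E\hat\Psi^2(s)-\hat c$ decays exponentially for $s>N$, uniformly in $\eps$. For such $s$ we have $\E\Psi^2(s)=c^{\tau_*}$. The claim follows.

Now $\hat\Psi$ is the convolution of $\hat P$ with the even extension of $\xi_\eps|_H$. The covariance of this extension differs from $C_\eps$ only for points on opposite sides of $\partial H$. Write $w=(w',w_d)\in\R^{1+d}$, and let $\Gamma(t,x)=\frac12\int_{|t|}^\infty e^{-r}P(r,x)\,dr$ be the convolution of $\hat P$ with $\hat P(-\,\cdot)$. Then
\begin{align*}
\hat b&=\int\!\!\int_{y_1,y_2>0}\Gamma(w',y_1+y_2)\big(C_\eps(w',y_1-y_2)-C_\eps(w',y_1+y_2)\big)\,dy\,dw'
=\frac12\int C_\eps J,\\
J(w)&=\int_{|w_d|}^\infty\Gamma(w',r)\,dr-|w_d|\,\Gamma(w).
\end{align*}
We have $C_\eps\ge0$, and the region $\|w\|>1$ contributes $O(1)$. If $d=3$, then $\Gamma(w)\asymp\|w\|^{-1}$ near $0$. Hence $J(w)\to+\infty$ as $w\to0$, and $\hat b\to+\infty$.

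If $d=4$, define $J_0$ like $J$, but from
\[
\Gamma_0(t,x)=\frac12\int_{|t|}^\infty P(r,x)\,dr=\frac{1-e^{-|x|^2/4|t|}}{8\pi^2|x|^2}.
\]
The difference $\Gamma_0-\Gamma$ has only a logarithmic singularity, so $J=J_0+O(1)$ on the unit ball. The function $r\mapsto r^2\Gamma_0(w',r)$ is increasing, strictly so if $w'\ne0$. It follows that $J_0\ge0$, with strict inequality for $w'\ne0$. Also, $J_0$ is parabolically homogeneous of degree $-1$. By scaling,
\[
\int_{\|w\|\le1}C_\eps J_0=\eps^{5-2\theta}\int_{\|w\|\le1/\eps}C_1J_0 .
\]
For $\theta>5/2$, the last integral has a finite positive limit. For $\theta=5/2$, the lower limit of the left-hand side is at least $\int_{|x|<1}|x|^{-3}J_0(0,x)\,dx=\infty$.
\end{proof}

\section{Cumulants and models}\label{s:models}

\subsection{Bounds on cumulants}

To compare two approximations, fix two triples $(\eps,\rho,a)$ and $(\eps',\rho',a')$. Each tree of a forest is assigned one of them, which its subtrees inherit. Let $\kappa^\cF_\mu$ be the joint cumulant of $W^{\tau_1}_\mu,\dots,W_\mu^{\tau_n}$, viewed as a distribution indexed by $\cF$. It has range $\mu$.

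Let $M$ be the sum of $|\tilde C|+|x||\nabla_x\tilde C|$ over all covariances $\tilde C$ of ordered pairs of components of the two mollified noises. Each $\tilde C$ is the convolution of an entry of $C$ with some $\tilde\rho$, and
\[
x_i\partial_j(C*\tilde\rho)=(x_i\partial_jC)*\tilde\rho+C*\partial_j(x_i\tilde\rho).
\]
The same identity, applied to the two factors of $\tilde\rho$, shows that $\partial_j(x_i\tilde\rho)$ is bounded in $L^1$. Hence \eqref{e:M} holds uniformly in $\eps$ and $\eps'$.

\begin{proposition}\label{p:cum}
For every forest, $\kappa^\cF_\mu\prec_\mu\mu^{|\cF|}$. Suppose that $\eps,\eps'\to0$ and $a,a'\to a_0\in[0,\infty]$. Then in every geometry $\kappa^\cF_\mu$ converges as a distribution. The limit depends neither on the mollifiers nor on the assignment of the triples.
\end{proposition}

\begin{proof}
We use induction on the number of edges.

\emph{Forests without edges.} The only nonzero cumulants are $\one_Q$, $\delta_\Sigma$ and $\one_Q(z)\one_Q(z')\tilde C(z-z')$. For the first two, the claim follows from \eqref{e:chart}. The third is $O_\mu(\mu^{-2\theta})$ by the definition of $\sm_\mu$. In a chart the Jacobians are $1+O(h)$, and
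\[
|\tilde C(\Phi z-\Phi z')-\tilde C(z-z')|\les h\int_0^1M(\Phi_sz-\Phi_sz')\,ds,
\]
because $\Phi-\mathrm{id}$ has Lipschitz constant $O(h)$. This gives the comparison. The value of the third cumulant on $\psi$ is the integral of $\tilde C$ against
\[
w\mapsto\int\one_Q(z)\one_Q(z-w)\psi(z,z-w)\,dz .
\]
This function is continuous and compactly supported. Since $C$ is a measure, the value converges.

\emph{The increments.} Let $\cF$ have an edge, and put $X_\nu=\kappa^\cF_\nu-\kappa^\cF_{\nu/2}$. By \eqref{e:flow} and the formula for cumulants of products \cite{LS59},
\begin{equation}\label{e:X}
X_\nu=\sum_{A\ne\emptyset}\dot K_\nu^A\sum_{\mathcal P}\bigotimes_{\mathcal B\in\mathcal P}\kappa^{\mathcal B}_{\nu/2}.
\end{equation}
Here $\mathcal P$ runs over those partitions of the trees of $\cF\setminus A$ whose blocks connect $\tau_1,\dots,\tau_n$. Each block is a forest with fewer edges than $\cF$. We claim that
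\begin{equation}\label{e:Xbound}
X_\nu\prec_\nu\nu^{|\cF|}.
\end{equation}
Test one term against $\psi$ as in Definition \ref{d:O}. All vertices of $\tau_i$ then lie within $O(\nu)$ of $z_i$. Apply the induction hypothesis to one block after another. The forest $\cF\setminus A$ has $n+|A|$ trees, and $|\dot K^A_\nu|_{\nu,r}\les\prod_{e\in A}\nu^{|e|-\fs}$. The total exponent of $\nu$ is therefore
\[
(n+|A|)\fs+|\cF\setminus A|+\sum_{e\in A}(|e|-\fs)=n\fs+|\cF| .
\]
To bound the product of the weights, choose a spanning tree in each block and identify the pieces of each $\tau_i$. The result is a connected graph on $\{1,\dots,n\}$. Keep a spanning tree of this graph and bound the other factors $\sm_\nu$ by a constant. What remains is at most $\sw_\nu(z_1,\dots,z_n)$, with a larger $L$.

In a chart, expand the difference of the two products as a telescoping sum. Each summand contains one difference of cumulants or one difference of kernels. The former gives a factor $h^\gamma$ by induction, and the latter does so by Lemma \ref{l:kernels}(iii) and \eqref{e:chart}. This proves \eqref{e:Xbound}.

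\emph{Summation for $n\ge2$.} One of the $W_0^{\tau_i}$ is deterministic, so $\kappa^\cF_\nu\to0$ as $\nu\to0$. Hence $\kappa^\cF_\mu=\sum_{\nu\le\mu}X_\nu$. By Lemma \ref{l:coarse}, $X_\nu\prec_\mu\nu^{|\cF|}(\nu/\mu)^{2\theta(n-1)}$. By Lemma \ref{l:trees}(i),
\[
|\cF|+2\theta(n-1)\ge(n-2)\theta+\delta>0 .
\]
The sum is therefore $\prec_\mu\mu^{|\cF|}$.

\emph{Summation for $n=1$.} We may assume that the tree $\tau$ is even. The family $X_\nu=U^\tau_\nu-U^\tau_{\nu/2}$ is local at scale $\nu$, and
\begin{equation}\label{e:sum}
\E W_\mu^\tau=U^\tau_\mu-\Lambda U^\tau_1=\sum_{\nu\le\mu}(X_\nu-\Lambda X_\nu)-\sum_{\mu<\nu\le1}\Lambda X_\nu .
\end{equation}
The first sum is $\prec_\mu\mu^{|\tau|}$ by Proposition \ref{p:loc}(ii), since $|\tau|+\beta>0$ in all three cases. The second sum vanishes unless $|\tau|\le0$ and $\tau$ contains a noise. In that case $|\tau|\notin\{0,-1\}$, as $\theta$ is irrational. Proposition \ref{p:loc}(i) then gives a geometric series dominated by $\nu\approx\mu$, and this sum is also $\prec_\mu\mu^{|\tau|}$.

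\emph{Convergence.} For fixed $\nu$, the distribution \eqref{e:X} converges by induction and Lemma \ref{l:kernels}(ii). For $n=1$ its constants converge as well, with $b$ converging pointwise and boundedly. The series above are dominated uniformly in the parameters, so we may pass to the limit term by term.
\end{proof}

\begin{corollary}\label{c:size}
Uniformly in $a$, one has $|c^\tau|\les\eps^{|\tau|}$ and $|c_v^\tau|+|b^\tau|\les\eps^{|\tau|+1}$.
\end{corollary}

\begin{proof}
Take $\mu\in(\eps/2,\eps]$ and write $U_1^\tau=U^\tau_\mu+\sum_{\nu>\mu}X_\nu$. The constants of $X_\nu$ are bounded by Proposition \ref{p:loc}(i). We have $\E|\xi_\eps(z)|^2\les\eps^{-2\theta}$. Thus Lemma \ref{l:crude} and induction on $n_\tau$ give $U^\tau_\mu=O_\mu(\mu^{|\tau|})$ in the flat geometries, which bounds the constants of $U^\tau_\mu$.
\end{proof}

\subsection{Convergence of the models}

From now on $Q=Q_1$. Fix a large $r$. For a distribution indexed by one tree, let $\|X\|_\mu$ be the best value of $LA$ in \eqref{e:O}. A \emph{model} is a pair $(W,a)$, where $W=(W_\mu^\tau)_{\tau,\,0<\mu\le\mu_0}$ is a family with the following properties. Each $W^\tau_\mu$ has range $\mu$ and is supported where all variables lie in $\bar Q_1$. The identity \eqref{e:flow} holds with the kernels for the parameter $a$. Finally,
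\[
\|W\|:=\max_\tau\sup_\mu\ \mu^{\delta/2-|\tau|}\,\|W_\mu^\tau\|_\mu<\infty .
\]
We write $W^{\eps,a}$ for the family defined in \eqref{e:W}.

\begin{proposition}\label{p:models}
Let $r$ be large enough, and let $(\eps,a)\to(0,a_0)$. Then $W^{\eps,a}$ converges in probability, in the norm $\|\cdot\|$. The limit $(W^{a_0},a_0)$ is a model and does not depend on $\rho$.
\end{proposition}

\begin{proof}
For two triples, with families $W$ and $W'$, we have
\[
\E\,W^\tau_\mu(\psi)\,W'^{\tau}_\mu(\psi)=\kappa_\mu^{(\tau,\tau)}(\psi\otimes\psi)+\E W_\mu^\tau(\psi)\,\E W'^\tau_\mu(\psi).
\]
By Proposition \ref{p:cum}, $W^\tau_\mu(\psi)$ is thus Cauchy in $L^2$, with a limit independent of $\rho$. If the root of $\psi$ lies in a ball of radius $O(\mu)$, its $L^2$ norm is $\les\mu^{\fs+|\tau|}|\psi|_{\mu,r_0}$ for some $r_0$. These variables are Gaussian polynomials of degree at most $N$, so both statements hold in every $L^k$.

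Cover $\bar Q_1$ by $O(\mu^{-\fs})$ balls of radius $\mu$. For a ball with centre $z$, take the Fourier basis of a box of parabolic size $O(\mu)$ around $(z,\dots,z)$. Multiply it by a cutoff at scale $\mu$ that equals $1$ where all $\|z_v-z\|\le4N\mu$, and call the resulting functions $\phi_j$. Then $|\phi_j|_{\mu,r_0}\les\langle j\rangle^{r_0}$. Let $\psi$ have its root in $B(z,2\mu)$ and $|\psi|_{\mu,r}\le1$. Extending $\psi$ and expanding it in a Fourier series gives
\[
|W^\tau_\mu(\psi)|\les\sum_j\langle j\rangle^{-r}\,|W^\tau_\mu(\phi_j)| .
\]
For large $r$ we conclude that $\E\|W^\tau_\mu\|_\mu^k\les\mu^{k|\tau|-\fs}$. For $k>2\fs/\delta$, this is summable over $\mu$ after multiplication by $\mu^{k(\delta/2-|\tau|)}$. Apply the same estimate to $W-W'$. Dominated convergence in $j$ and $\mu$ then gives $\E\|W-W'\|^k\to0$. The support properties and \eqref{e:flow} pass to the limit.
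\end{proof}

\section{Proofs of the main results}\label{s:proofs}

Let $u_{\eps,a}$ be the solution of \eqref{e:eSPDE} with boundary condition
\begin{equation}\label{e:robin}
\partial_\nn u+a(u-u_0)=f_\partial(x,u)-\fB_\eps^a(x,\nn,u),
\end{equation}
read as $u=u_0$ when $a=\infty$. To incorporate the initial condition, we add $\Delta u_0$ to $f_0$, and we subtract a smooth extension of $\partial_\nn u_0$ from $f_\partial$. This changes $\Upsilon_v$ only at leaves of type $0$ or $\partial$. So it affects neither the trees, nor the numbers $\omega_v$, nor the counterterms.

Given a model, define the $\R^q$-valued distributions $F_\mu[\varphi]=\sum_{n=1}^NF^n_\mu[\varphi]$ by
\begin{equation}\label{e:F}
F_\mu^n[\varphi](\psi)=\frac1{n!}\sum_{n_\tau=n}W^\tau_\mu\Big(\psi^{i_o}(z_o)\prod_v\Upsilon_v\big(x_v,\varphi(z_v),\nabla\varphi(z_v)\big)\Big).
\end{equation}
For $W^{\eps,a}$ this also makes sense at $\mu=0$, and \eqref{e:counterterms} gives
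\[
F_0[u]=\one_{Q_1}\Big(f_0+\sum_{\ft=1}^m f_\ft\,\xi_{\ft,\eps}-\fC_\eps\Big)+\delta_\Sigma\,(f_\partial-\fB_\eps^a).
\]
The mild form of \eqref{e:eSPDE} and \eqref{e:robin} is therefore
\begin{equation}\label{e:mild}
u=u_0+GF_0[u].
\end{equation}
This includes $a=\infty$, because the Dirichlet kernel annihilates the surface term.

\subsection{The fixed point problem}

Let $\cX_\mu$ be the space of functions on $\R\times\bar D$ with norm
\[
\|\varphi\|_{\cX_\mu}=\mu^{-\alpha_-}|\varphi|_{\mu,r}+\mu^{1-\alpha}|\nabla\varphi|_{\mu,r}.
\]
Let $\cY_\mu$ be the space of distributions of one variable that are supported in $\bar Q_1$, with norm $\|\cdot\|_\mu$. For $\nu\le\mu$, the definitions and Lemma \ref{l:kernels}(ii) give
\begin{equation}\label{e:embed}
\|\varphi\|_{\cX_\nu}\le\|\varphi\|_{\cX_\mu},\qquad\|g\|_\mu\les\|g\|_\nu,\qquad\|\dot K_\mu g\|_{\cX_\mu}\les\mu^{2-\alpha}\|g\|_\mu .
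\end{equation}
In this subsection, constants may depend on an upper bound for $\|W\|$.

\begin{lemma}\label{l:F}
The map $F^n_\mu:\cX_\mu\to\cY_\mu$ is smooth. On bounded sets, it and each of its derivatives are $\les\mu^{\alpha-2+n\delta/2}$. Moreover, let
\[
\cH_\mu(\varphi,\cR)=F_{\mu/2}\big[\varphi+\dot K_\mu(F_\mu[\varphi]+\cR)\big]-F_\mu[\varphi],
\]
viewed as a $\cY_\mu$-valued function of $(\varphi,\mu^{-1}\cR)$ in a bounded subset of $\cX_\mu\times\cY_\mu$. Then its norm and its Lipschitz constant are $\les\mu^{1+\delta/2}$.
\end{lemma}

\begin{proof}
The norms $|\cdot|_{\mu,r}$ are algebra norms, uniformly in $\mu$. Hence $\varphi\mapsto\Upsilon_v(x,\varphi,\nabla\varphi)$ and its derivatives are $\les\mu^{\omega_v}$ in this norm on bounded subsets of $\cX_\mu$. The first claim now follows from Lemma \ref{l:trees}(i).

Put $F_\mu^{(\lambda)}=\sum_n\lambda^nF^n_\mu$. The equation $Y=F^{(\lambda)}_{\mu/2}[\varphi+\dot K_\mu Y]$ has a unique solution among formal power series in $\lambda$ without constant term. By Taylor's formula, it is the sum over $j\ge1$ and over rooted trees on $\{1,\dots,j\}$, with weight $1/j!$, of the following expression. A node with $k$ children carries $D^kF^{(\lambda)}_{\mu/2}[\varphi]$, and an edge carries $\dot K_\mu$.

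Now insert \eqref{e:F}. Each node becomes a tree $\sigma$. By Leibniz' rule, each of its outgoing edges is attached to a vertex of $\sigma$ and receives an index $j_e$. We obtain a tree $\tau$ with a marked set of edges $A$. There are $n_\tau!/\prod n_\sigma!$ ways to distribute the labels, and $j!$ orderings of the trees of $\tau\setminus A$. So each labelled pair $(\tau,A)$ has weight $\lambda^{n_\tau}/n_\tau!$. By \eqref{e:flow}, $Y$ agrees with $F^{(\lambda)}_\mu[\varphi]$ up to order $N$.

It follows that
\[
E(\lambda,\varphi)=F^{(\lambda)}_{\mu/2}\big[\varphi+\dot K_\mu F_\mu^{(\lambda)}[\varphi]\big]-F_\mu^{(\lambda)}[\varphi]
\]
is $O(\lambda^{N+1})$. By the first claim and \eqref{e:embed}, the map $(s,\varphi)\mapsto\mu^{2-\alpha}E(s\mu^{-\delta/2},\varphi)$ has uniformly bounded derivatives for $s\in[0,1]$ and bounded $\varphi$. Apply Taylor's formula in $s$, at $s=\mu^{\delta/2}$. It bounds $\cH_\mu(\varphi,0)$ and its derivative in $\varphi$ by a multiple of $\mu^{\alpha-2+(N+1)\delta/2}\le\mu^{1+\delta/2}$. Finally, $\cH_\mu(\varphi,\cR)-\cH_\mu(\varphi,0)$ is an average of derivatives of $F_{\mu/2}$ in the direction $\dot K_\mu\cR$. Its norm and its Lipschitz constant are thus $\les\mu^{\alpha-2+\delta/2}\mu^{2-\alpha}\mu$.
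\end{proof}

Given $\mu_*\le\mu_0$ and $T<1$, put $S(z,z')=\chi\big(\frac{t-t'}{2T}\big)(G-K_{\mu_*})(z,z')$. Then $S+K_{\mu_*}=G$ for $t-t'\le T$. We look for $(\varphi_\mu,\cR_\mu)_{\mu\le\mu_*}$ such that, with $g_\mu=F_\mu[\varphi_\mu]+\cR_\mu$,
\begin{equation}\label{e:FP}
\varphi_\mu=u_0+Sg_{\mu_*}+\sum_{\mu<\nu\le\mu_*}\dot K_\nu g_\nu,\qquad
\cR_\mu=\sum_{\nu\le\mu}\cH_\nu(\varphi_\nu,\cR_\nu).
\end{equation}

\begin{proposition}\label{p:FP}
For every $A>0$ there are $\mu_*$ and $T$ with the following properties. For every model with $\|W\|\le A$, the system \eqref{e:FP} has a unique solution in the ball
\[
\sup_\mu\big(\|\varphi_\mu-u_0\|_{\cX_\mu}\vee\mu^{-1}\|\cR_\mu\|_\mu\big)\le1 .
\]
The distribution $g=g_\mu$ does not depend on $\mu$. The restrictions of $\varphi_\mu$ to $Q_1$ converge in $\cC_T^\alpha$ as $\mu\to0$, and their limit $u(W,a)$ is a continuous function of $(W,a)$.
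\end{proposition}

\begin{proof}
On the ball, $\dot K_\nu g_\nu$ has norm and Lipschitz constant $\les\nu^{\delta/2}$ in $\cX_\nu$. By \eqref{e:embed} and Lemma \ref{l:F}, both sums in \eqref{e:FP} thus contribute $O(\mu_*^{\delta/2})$ to the norm and to the Lipschitz constant of the right-hand side. Fix $\mu_*$ so that these contributions are at most $1/4$. The kernel $G-K_{\mu_*}$ is smooth and vanishes for $t\le t'$, so it vanishes to infinite order at $t=t'$. Hence $S\to0$ in every $C^k$ as $T\to0$, uniformly in $a$. For small $T$ we obtain a contraction of the ball.

Each summand in \eqref{e:FP} is continuous in $(W,a)$, and the tails are uniformly small. So the fixed point is continuous in $(W,a)$. It satisfies $\varphi_{\mu/2}=\varphi_\mu+\dot K_\mu g_\mu$. Therefore $\cR_\mu-\cR_{\mu/2}=F_{\mu/2}[\varphi_{\mu/2}]-F_\mu[\varphi_\mu]$, which says that $g_\mu=g_{\mu/2}$. In particular, $\|g\|_\mu\les\mu^{\alpha-2+\delta/2}$ for all $\mu\le\mu_*$.

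For the last claim it suffices to show that $\dot K_\nu g$, restricted to $Q_1$, has $\cC^\alpha_T$ norm $\les\nu^{\delta/2}$. We have $|\dot K_\nu g|_{\nu,r}\les\nu^{\alpha+\delta/2}$. This settles the case $\alpha>0$. For $\alpha<0$, it settles test functions of scale at most $\nu$.

Let $\alpha<0$, and let $\psi$ be supported in a ball of radius $\mu\in[\nu,\mu_*]$, with $|\psi|_{\mu,r}\le1$. On $\bar Q_1$, write $\dot K_\nu^*(\one_{Q_1}\psi)=\psi'+\psi''$. Here $\psi'$ is obtained by applying the adjoint of the whole-space kernel to $\psi$, so $|\psi'|_{\mu,r}\les\nu^2$. The function $\psi''$ is supported within $O(\nu)$ of $\partial Q_1$, and $|\psi''|_{\nu,r}\les\nu^2$. By \eqref{e:count},
\[
\mu^{-\fs}\Big|\int_{Q_1}\psi\,\dot K_\nu g\Big|\les\nu^2\|g\|_\mu+\frac{\nu^3}{\mu}\|g\|_\nu\les\nu^{\delta/2}\mu^\alpha,
\]
where the last step uses $\alpha>-1$.
\end{proof}

\subsection{Identification of the solution}

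\begin{lemma}\label{l:ident}
Let $\eps>0$ and $\|W^{\eps,a}\|\le A$. Then $u_{\eps,a}$ exists on $[0,T]$ and equals $u(W^{\eps,a},a)$ there.
\end{lemma}

\begin{proof}
In this proof, constants depend on $\eps$ and on the realisation of the noise. For $\beta\in[\alpha,1]$, define the \emph{gain} of a monomial of $F_0$ to be
\[
k\beta_-+l(\beta-1)+2-\beta\ \text{ in the bulk},\qquad k\beta_-+1-\beta\ \text{ on }\Sigma .
\]
At $\beta=\alpha$, every gain is at least $\delta$. For the original nonlinearities this is \eqref{e:subcrit}. For the counterterms it follows from Lemma \ref{l:trees}(i): they have $|\tau|\le0$, and a derivative or a surface measure costs at most $1$ and occurs only if $|\tau|\le-1$. At $\beta=1$, the gains equal $1$ in the bulk and $0$ on $\Sigma$. Being concave in $\beta$, they are bounded away from $0$ on compact subsets of $[\alpha,1)$.

Suppose that
\begin{equation}\label{e:boot}
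\|\varphi_\mu\|_\infty\les\mu^{\beta_-},\qquad\|\nabla\varphi_\mu\|_\infty\les\mu^{\beta-1},
\end{equation}
as is the case for $\beta=\alpha$. By \eqref{e:W} and \eqref{e:F}, $F_\mu[\varphi_\mu]$ is a finite sum of measures given by integrals as in Lemma \ref{l:crude}. Each node carries a monomial of $F_0$, evaluated at $\varphi_\mu$. This monomial is differentiated in $u$ for each outgoing kernel $K_\mu$, and in $p$ for each outgoing kernel $\nabla K_\mu$. The terms with one node add up to $F_0[\varphi_\mu]$. Lemma \ref{l:crude} and the power counting \eqref{e:vertex} show that the mass of a term on any ball of radius $\mu$ is
\begin{equation}\label{e:mass}
\les\mu^{\fs+\beta-2+s},\qquad s=\text{the sum of the gains of its nodes}.
\end{equation}
Recall that $g=F_\mu[\varphi_\mu]+\cR_\mu$ and $\|\cR_\mu\|_\mu\le\mu$. Hence $\|g\|_\mu\les\mu^{\beta-2+s_0}+\mu$, where $s_0$ is the smallest gain. By \eqref{e:FP}, the bounds \eqref{e:boot} then hold for every exponent in $[\alpha,(\beta+s_0)\wedge1)$. Iterating, they hold for every $\beta\in[\alpha,1)$.

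Take $\beta>3/4$ so close to $1$ that the bulk gains exceed $3/4$. The boundary gains equal $1-\beta$, and terms with a boundary node are supported within $N\mu$ of $\Sigma$. Thus \eqref{e:mass} gives
\[
|\dot K_\mu g|\les\mu,\qquad|\nabla\dot K_\mu g|\les\mu^{1/2}+\one_{|x|_\partial\le2N\mu}.
\]
So $\varphi_\mu\to u$ uniformly, and $\nabla\varphi_\mu\to\nabla u$ in every $L^k(Q_1)$, $k<\infty$. In particular $F_0[\varphi_\mu]\to F_0[u]$. By \eqref{e:mass} again, the terms with at least two nodes have total mass
\[
\les\mu\cdot\mu^{\beta-2+2(1-\beta)}+\mu^{\beta-2+3/2}\longrightarrow0 .
\]
Hence $g=F_0[u]$. Letting $\mu\to0$ in \eqref{e:FP} gives $u=u_0+(S+K_{\mu_*})F_0[u]$, which is \eqref{e:mild} on $[0,T]$.
\end{proof}

\subsection{Conclusion}

\begin{proposition}\label{p:main}
As $(\eps,a)\to(0,a_0)$ with $a_0\in[0,\infty]$, the solutions $u_{\eps,a}$ converge locally to a limit that does not depend on $\rho$.
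\end{proposition}

\begin{proof}
Let $A=\lceil\|W^{a_0}\|\rceil+1$, and let $T$ be the corresponding time from Proposition \ref{p:FP}. By Proposition \ref{p:models}, $\|W^{\eps,a}\|\le A$ with probability tending to $1$. On this event, Lemma \ref{l:ident} gives $u_{\eps,a}=u(W^{\eps,a},a)$ on $[0,T]$. By continuity, this converges in probability in $\cC_T^\alpha$ to $u(W^{a_0},a_0)$. Both $\delta$ and the initial increase of $\theta$ can be taken arbitrarily small without changing the counterterms. So every exponent below $2-\theta$ is reached.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:D}]
Apply Proposition \ref{p:main} with $a=a_0=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:N}]
The convergence is Proposition \ref{p:main} with $a=a_0=0$. Replacing $\xi$ by $\sigma\xi$ multiplies $W^\tau_\mu$ by $\sigma^j$, where $j$ is the number of noise vertices of $\tau$. As $\sigma\to0$, the limiting model therefore tends to the model of the noise $0$. That model has no counterterms. By Lemma \ref{l:ident} it yields the deterministic solution, and the continuity in Proposition \ref{p:FP} concludes the proof.
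\end{proof}

\begin{proof}[Proof of Theorem \ref{t:triv}]
Consider an even tree all of whose leaves are noises. Let it have $k$ other vertices, and let $\prod_v\Upsilon_v$ be a multiple of $u^j$. There are $2k+1-j\ge2$ leaves, so $j$ is odd, and
\[
|\tau|=2k(3-\theta)-2+(j-1)(\theta-2).
\]
If $j\ge3$, then $k\ge2$ and $|\tau|>0$. Hence only $j=1$ contributes to the counterterms. The noise and the kernels are invariant under spatial isometries, so $c_v^\tau=0$ and $b^\tau$ does not depend on $\nn$. Thus $\fC_\eps=-A_\eps u$ and $\fB^a_\eps=-B_\eps(a)u$, where $B_\eps(\cdot)$ is continuous on $[0,\infty]$.

The trees with $k=1$ are the three labellings of $\tau_*$, and they contribute $3b^{\tau_*}$ to $B_\eps(a)$. Trees with $k\ge2$ contribute only if $\theta\ge11/4$. By Corollary \ref{c:size}, their contribution is $O(\eps^{11-4\theta-\kappa})$ for every $\kappa>0$, hence $o(\eps^{5-2\theta})$. Lemma \ref{l:sign} now gives the claims on $B_\eps=B_\eps(0)$. It also shows that $B_\eps(a)\to+\infty$ uniformly for $a$ in bounded sets.

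For small $\eps$, the continuous function $a\mapsto a-B_\eps(a)$ is smaller than $\lambda_\eps$ at $a=0$, and it tends to $+\infty$ as $a\to\infty$. So there is $a_\eps\in(0,\infty)$ with
\[
a_\eps-B_\eps(a_\eps)=\lambda_\eps .
\]
Since $\lambda_\eps$ is bounded below, no subsequence of $a_\eps$ can stay bounded. Thus $a_\eps\to\infty$. As $u_0$ vanishes on $\partial D$, the condition \eqref{e:robin} with $a=a_\eps$ is exactly $\partial_\nn u+\lambda_\eps u=0$. Hence $u_\eps=u_{\eps,a_\eps}$, and Proposition \ref{p:main} with $a_0=\infty$ shows that it converges locally to $u^\Dir$.
\end{proof}

\appendix
\section{Heat kernel estimates, uniformly in the Robin parameter}\label{s:app}

\begin{proof}[Proof of Lemma \ref{l:kernels}]
\emph{Step 1: local regularity.} Let $v$ solve the heat equation and the boundary condition in the intersection of $\R\times\bar\cO$ with a small parabolic ball $B(z,\lambda)$. We claim that $\lambda^{|k|}|\partial^kv(z)|\les\sup|v|$, uniformly in $a$. For fixed $a$ this is classical, so $v$ is smooth, and only the uniformity near the boundary needs an argument.

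Rescale to $\lambda=1$ and use the coordinates of a curved chart, with $x_d=|x|_\partial$. The Laplacian becomes
\begin{equation}\label{e:normal}
\partial_d^2+\sum_{i,j<d}g^{ij}\partial_i\partial_j+\text{first order terms},
\end{equation}
and the boundary condition has constant coefficients. Every tangential derivative $w$ of $v$ therefore satisfies the same boundary condition. Multiply the equation for $w$ by $\eta^2w$, where $\eta$ is a cutoff, and integrate. The boundary term $a\int_\Sigma\eta^2w^2$ has the favourable sign, and it is absent for $a=\infty$. By induction on the order of $w$, we obtain local $L^2$ bounds on $\nabla w$ and on $\sqrt a\,w|_\Sigma$ that do not depend on $a$. Multiplying the equation for $v$ by $\eta^2\partial_tv$ then bounds $\partial_tv$ locally in $L^2$. Since $\partial_tv$ is again a solution, this can be iterated. Higher normal derivatives are read off from the equation, and Sobolev embedding proves the claim.

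\emph{Step 2: bounds on $G$ and $Z$.} By the maximum principle, $G$ is nonnegative and bounded by the Neumann kernel. The latter is $\les P(L(t-t'),x-x')$ for some $L$ on bounded time intervals, see \cite[Thm~3.2.9]{Dav89} for $D$; on a half-space it is explicit. Applying Step 1 in each variable gives, on bounded time intervals and with a larger $L$,
\begin{equation}\label{e:gauss}
|\partial^kG(z,z')|\les(t-t')^{-|k|/2}P(L(t-t'),x-x')\les\|z-z'\|^{-d-|k|}.
\end{equation}
We deduce that
\begin{equation}\label{e:Z}
|\partial^kZ(z,z')|\les\big(\|z-z'\|+|x|_\partial\big)^{-d-|k|}.
\end{equation}
Let $\nu=|x'|_\partial$. For $\|z-z'\|\ge\nu/4$, this follows from \eqref{e:gauss}. In the cylinder $|x-x'|\le\nu/2$, the function $Z(\cdot,z')$ is caloric and vanishes for $t\le t'$. It is $\les\nu^{-d}$ on the lateral boundary, hence also inside. In the interior, $Z$ also solves the backward heat equation in $z'$. Interior estimates in both variables give \eqref{e:Z}.

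Claim (i) is now immediate. On the supports of $\dot K_\mu$ and $G-K_\mu$, the kernel $P$ occurs only where $\|z-z'\|\gtrsim\mu$, and $Z$ occurs only where $\|z-z'\|+|x|_\partial\gtrsim\mu$. This gives the bound and the smoothness in (ii). The Robin forms are monotone in $a$, and they increase to the Dirichlet form as $a\to\infty$. By monotone convergence of forms \cite{Sim78}, the semigroups are strongly continuous in $a\in[0,\infty]$. The uniform bounds on all derivatives upgrade this to the continuity stated in (ii).

\emph{Step 3: comparison of $G$.} In a flat chart the difference in (iii) is zero, so consider a curved chart at $y$. Fix $x'\in\cU$ and $t'=0$, and put $\tilde G(z)=G^D(\Phi z,\Phi z')$. Let $\eta$ be a fixed cutoff in the domain of $\Phi$, equal to $1$ near $y$, with $\partial_d\eta=0$ on $\partial H$. Then $\eta\tilde G$ satisfies the boundary condition of $G^H$, and its initial value is $(1+O(R))\delta_{x'}$. By \eqref{e:normal},
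\[
(\partial_t-\Delta)(\eta\tilde G)=\sum_{i,j<d}\partial_i(e_{ij}\partial_j\tilde G)+e\cdot\nabla\tilde G+e_0\tilde G .
\]
The coefficients are bounded and compactly supported, and $|e_{ij}(w)|\les|w-y|\le R+|w-x'|$.

Apply Duhamel's formula with $G^H$, and integrate the tangential derivative $\partial_i$ by parts. There is no boundary term. Use \eqref{e:gauss} for both kernels, and absorb $|w-x'|$ into the Gaussian at the price of a factor $\sqrt s$, where $s$ is the intermediate time. Since $\int_0^t(t-s)^{-1/2}s^{-1/2}\,ds$ is a constant, we find for $x\in\cU$ and $t\le R^2$ that
\begin{equation}\label{e:Gcomp}
|\tilde G(z)-G^H(z,z')|\les(R+\sqrt t)\,P(L't,x-x')\les R\,\|z-z'\|^{-d}.
\end{equation}

\emph{Step 4: comparison of $Z$.} Since $\Phi x-\Phi x'=x-x'+O(R|x-x'|)$, the bound \eqref{e:Gcomp} also holds for $P(\Phi z-\Phi z')-P(z-z')$. Let $E(z)=Z^D(\Phi z,\Phi z')-Z^H(z,z')$ and $\nu=|x'|_\partial$. We have shown that
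\begin{equation}\label{e:Zcomp}
|E(z)|\les R\,\big(\|z-z'\|+|x|_\partial\big)^{-d}
\end{equation}
when $\|z-z'\|\ge\nu/4$. In the cylinder $|x-x'|\le\nu/2$, $t\le\nu^2$, replace $\Phi x$ by $\Phi x'+x-x'$ in the definition of $E$. By \eqref{e:Z}, this changes $E$ by $O(R\nu^{-d})$. The new function is caloric and vanishes for $t\le0$. The maximum principle therefore extends \eqref{e:Zcomp} to the cylinder.

The chart preserves $|x|_\partial$, and it changes $\chi(|x-x'|/\mu)$ by $O(R)$. Hence the difference in (iii) is $\les R\mu^{-d}$ in supremum norm. By (ii), it is $\les\mu^{-d}$ in every norm $|\cdot|_{\mu,r'}$. The interpolation inequality $|\cdot|_{\mu,r}\les|\cdot|_{\mu,0}^\gamma|\cdot|_{\mu,r'}^{1-\gamma}$, valid for $r'\ge r/(1-\gamma)$, completes the proof.
\end{proof}

\begin{thebibliography}{BCCH21}
\small
\bibitem[BCCH21]{BCCH21} Y.~Bruned, A.~Chandra, I.~Chevyrev, M.~Hairer. Renormalising SPDEs in regularity structures. \emph{J. Eur. Math. Soc.} 23 (2021).
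\bibitem[BHZ19]{BHZ19} Y.~Bruned, M.~Hairer, L.~Zambotti. Algebraic renormalisation of regularity structures. \emph{Invent. Math.} 215 (2019).
\bibitem[BK22]{BK22} M.~Borji, C.~Kopper. Perturbative renormalization of $\phi_4^4$ theory on the half space $\R^+\times\R^3$ with flow equations. arXiv:2204.04326.
\bibitem[BM25]{BM25} Y.~Bruned, A.~Minguella. Renormalisation in the flow approach for singular SPDEs. arXiv:2504.04885.
\bibitem[BSS25]{BSS25} L.~Broux, H.~Singh, R.~Steele. Renormalised models for variable coefficient singular SPDEs. arXiv:2507.06851.
\bibitem[CF24]{CF24} A.~Chandra, L.~Ferdinand. A flow approach to the generalized KPZ equation. arXiv:2402.03101.
\bibitem[CH16]{CH16} A.~Chandra, M.~Hairer. An analytic BPHZ theorem for regularity structures. arXiv:1612.08138.
\bibitem[CvZ21]{CvZ21} K.~Chouk, W.~van Zuijlen. Asymptotics of the eigenvalues of the Anderson Hamiltonian with white noise potential in two dimensions. \emph{Ann. Probab.} 49 (2021).
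\bibitem[Dav89]{Dav89} E.~B.~Davies. \emph{Heat kernels and spectral theory}. Cambridge University Press, 1989.
\bibitem[DD81]{DD81} H.~W.~Diehl, S.~Dietrich. Field-theoretical approach to static critical phenomena in semi-infinite systems. \emph{Z. Phys. B} 42 (1981).
\bibitem[DGR23]{DGR23} P.~Duch, M.~Gubinelli, P.~Rinaldi. Parabolic stochastic quantisation of the fractional $\Phi^4_3$ model in the full subcritical regime. arXiv:2303.18112.
\bibitem[Duc21]{Duc21} P.~Duch. Flow equation approach to singular stochastic PDEs. arXiv:2109.11380.
\bibitem[FMM26]{FMM26} L.~Ferdinand, S.~Mackowiak, A.~Minguella. Stochastic PDE construction of some non-local or non-translation-invariant Anderson operators in the full subcritical regime. arXiv:2610.05391.
\bibitem[GH19]{GH19} M.~Gerencs\'er, M.~Hairer. Singular SPDEs in domains with boundaries. \emph{Probab. Theory Related Fields} 173 (2019).
\bibitem[GH22]{GH22} M.~Gerencs\'er, M.~Hairer. Boundary renormalisation of SPDEs. \emph{Comm. Partial Differential Equations} 47 (2022). arXiv:2110.03656.
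\bibitem[Hai14]{Hai14} M.~Hairer. A theory of regularity structures. \emph{Invent. Math.} 198 (2014).
\bibitem[HP21]{HP21} M.~Hairer, \'E.~Pardoux. Fluctuations around a homogenised semilinear random PDE. \emph{Arch. Ration. Mech. Anal.} 239 (2021).
\bibitem[Kup16]{Kup16} A.~Kupiainen. Renormalization group and stochastic PDEs. \emph{Ann. Henri Poincar\'e} 17 (2016).
\bibitem[Lab19]{Lab19} C.~Labb\'e. The continuous Anderson hamiltonian in $d\le3$. \emph{J. Funct. Anal.} 277 (2019).
\bibitem[LS59]{LS59} V.~P.~Leonov, A.~N.~Shiryaev. On a method of calculation of semi-invariants. \emph{Theory Probab. Appl.} 4 (1959).
\bibitem[MvZ22]{MvZ22} T.~Matsuda, W.~van Zuijlen. Anderson Hamiltonians with singular potentials. arXiv:2211.01199.
\bibitem[Sim78]{Sim78} B.~Simon. A canonical decomposition for quadratic forms with applications to monotone convergence theorems. \emph{J. Funct. Anal.} 28 (1978).
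\bibitem[Ste70]{Ste70} E.~M.~Stein. \emph{Singular integrals and differentiability properties of functions}. Princeton University Press, 1970.
\bibitem[Sym81]{Sym81} K.~Symanzik. Schr\"odinger representation and Casimir effect in renormalizable quantum field theory. \emph{Nuclear Phys. B} 190 (1981).
\end{thebibliography}

\end{document}
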